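\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\ep}{\varepsilon}
\newcommand{\Si}{\Sigma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{{\sc Multiplicity one for anisotropic widths}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the multiplicity one conjecture for the min-max widths of anisotropic
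area functionals. For a generic even elliptic integrand on a closed manifold of
dimension at least three, every smooth embedded minimal hypersurface that
realises one of the widths has multiplicity one, bounds a region and is
two-sided. This was known for the area functional, by a theorem of Zhou
\cite{Z}, and for the first anisotropic width of a three-manifold, by work of
Jiao-Zou \cite{JZ}. The proof rests on a Lipschitz map which collapses an open
set onto a minimal hypersurface at almost no cost in area.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Min-max theory assigns to a closed Riemannian manifold a sequence of numbers
$\omega_1\leq\omega_2\leq\cdots$, its widths, which play the role of
eigenvalues for the area of hypersurfaces. In low dimensions each width is the
area of a smooth minimal hypersurface whose components carry integer
multiplicities. Because of these multiplicities, a new width need not produce a
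new hypersurface. Marques-Neves \cite{MN1,MN2} conjectured that for a generic
metric the components are two-sided and occur only once. Chodosh-Mantoulidis
\cite{CM1} proved this for the Allen-Cahn construction in dimension three, and
Zhou \cite{Z} proved it for the Almgren-Pitts construction in dimensions three
to seven, by approximation with hypersurfaces of prescribed mean curvature.

The same questions arise for anisotropic functionals, in which the cost of a
piece of hypersurface depends on its tangent plane as well as its position.
Here there is no monotonicity formula, and the theory is much more recent.
Min-max hypersurfaces were constructed by De Philippis-De Rosa \cite{DD} and De
Philippis-De Rosa-Li \cite{DDL}. De Rosa-Halavati-Wang \cite{DHW} proved
removable singularity theorems that apply to families with several parameters,
and raised the problem of finding an anisotropic version of Zhou's theorem. De
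Rosa-Halavati \cite{DH} established a Weyl law, and showed that all the widths
are realised by smooth hypersurfaces for integrands close to area in dimensions
three to six. The closest result to ours is due to Jiao-Zou \cite{JZ}. Using
surfaces of prescribed anisotropic mean curvature, they show that for a generic
integrand on a three-manifold the \emph{first} width is realised by a two-sided
surface of multiplicity one, and they determine its Morse index.

In this paper we prove multiplicity one for \emph{all} widths, in every
dimension from three upwards, whenever the width is realised smoothly. The
integrand need not be close to area. Our argument uses no prescribed mean
curvature, curvature estimates or index bounds. It compares the widths of
nearby integrands directly.

\subsection{Definition of the widths}

Let $M$ be a smooth closed connected manifold of dimension $n+1\geq 3$, with a
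background Riemannian metric. An \emph{integrand} is a function
$F:T^*M\to[0,\infty)$, smooth and positive away from the zero section, such
that $F(z;t\nu)=|t|F(z;\nu)$ for all $t\in\R$, and such that $D^2_\nu F(z;\nu)$
is positive definite on $\nu^\perp$ for $\nu\neq0$. We write $\cE$ for the
space of integrands, with the topology of smooth convergence on the unit
cotangent bundle. The \emph{conformal class} of $F$ is
$$[F]:=\{e^uF\ :\ u\in C^\infty(M)\}\subset\cE.$$
The area functional of any Riemannian metric on $M$ is given by an integrand,
and conformal metrics give conformal integrands.

If $T$ is an $n$-rectifiable set of finite measure, or a rectifiable $n$-chain
modulo two, with unit conormal $\pm\nu_T$, we define a measure on $M$ and its
total mass by
$$\mu_T(Y):=\int_{T\cap Y}F(z;\nu_T)\,d\mathcal H^n,
\qquad \bF(T):=\mu_T(M).$$
A smooth embedded hypersurface is \emph{$F$-minimal} if it is a critical point
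of $\bF$.

Let $\cZ$ be the space of mod two boundaries $\partial\Omega$ of sets
$\Omega\subset M$ of finite perimeter, with the flat topology. The double cover
$\Omega\mapsto\partial\Omega$ defines a class $\lambda\in H^1(\cZ;\Z_2)$. For
$p\in\N$, a \emph{$p$-sweepout} is a continuous map $\Gamma:X\to\cZ$ from a
finite complex with $\Gamma^*\lambda^p\neq0$ and with no concentration of mass,
which means that
\begin{equation}\label{noconc}
\lim_{r\to0}\ \sup_{s\in X,\ z\in M}\mu_{\Gamma(s)}(B_r(z))=0.
\end{equation}
The collection $\cP_p$ of $p$-sweepouts does not depend on $F$. The
\emph{$p$-width} of $F$ is
$$\omega_p(F):=\inf_{\Gamma\in\cP_p}\ \sup_{s}\bF(\Gamma(s)).$$
It is finite, being comparable to the Riemannian $p$-width. It is also monotone
and homogeneous in $F$, and hence continuous on $\cE$.

\begin{defn}
A \emph{realisation} of $\omega_p(F)$ is a smooth closed embedded $F$-minimal
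hypersurface $\Si$, possibly disconnected, together with a locally constant
multiplicity $m:\Si\to\{1,2,\dots\}$, such that
$\omega_p(F)=\int_\Si m\,d\mu_\Si$.
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
There is a set $\cG\subset\cE$, which is a countable intersection of open sets
and meets every conformal class in a dense subset, with the following property.
If $F\in\cG$ and $p\in\N$, then every realisation $(\Si,m)$ of $\omega_p(F)$
satisfies:
\begin{enumerate}
\item[(i)] $m\equiv1$;
\item[(ii)] $\Si$ is the boundary of a smooth region in $M$, and in particular
is two-sided.
\end{enumerate}
\end{thm}

Thus the conclusion holds for a generic integrand, and also for a generic
multiple $e^uF$ of any given one. Realisations are supplied by the regularity
theory, for instance by the following result.

\begin{thm}[De Rosa-Halavati \cite{DH}]\label{realise}
Let $3\leq\dim M\leq6$. The area integrand of any Riemannian metric on $M$ has
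an open neighbourhood $\mathcal N\subset\cE$ such that $\omega_p(F)$ has a
realisation for every $F\in\mathcal N$ and every $p\in\N$.
\end{thm}

The two theorems together give:

\begin{cor}
In the setting of Theorem \ref{realise}, for every $F$ in the residual subset
$\cG\cap\mathcal N$ of $\mathcal N$ and every $p\in\N$, there is a smooth region
$\Omega_p\subset M$ whose boundary is $F$-minimal and satisfies
$\bF(\partial\Omega_p)=\omega_p(F)$.
\end{cor}

\begin{rmk}
The widths of every Riemannian metric have realisations when $3\leq\dim M\leq7$
\cite[Proposition 2.2]{IMN}. Theorem \ref{main} therefore also gives a new
proof of Zhou's multiplicity one theorem for the widths.
\end{rmk}

\begin{rmk}
We prove no new regularity theorem. For an arbitrary integrand the existence of
a smooth realisation is a separate question (see \cite{DDL,DHW} for dimension
three), and Theorem \ref{main} says nothing about hypersurfaces with
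singularities. We also do not address the Morse index.
\end{rmk}

Here is the idea of the proof. By the Baire category theorem we may suppose
that the realisation $(\Si,m)$ persists under small conformal changes of $F$.
In particular, the width does not change when we multiply $F$ by $1+\phi$,
where $\phi$ is a small multiple of $\dist(\cdot,\Si)^2$ near $\Si$. This small
factor is enough to pay for a map $\Phi:M\to M$ which flattens an open set onto
a disc in $\Si$. The reason is that points in $\Si$ have zero capacity, a fact
that also underlies the catenoid estimate of Ketover-Marques-Neves \cite{KMN}.
Once we apply $\Phi$ to a sweepout, each cycle covers the disc at most once,
because sheets cancel in pairs. On the other hand, $m$ can be read off from the
derivative of the width with respect to the conformal factor, and comparing the
two gives $m\leq1$. The method of varying the metric in order to study the
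hypersurfaces that realise the widths comes from Irie-Marques-Neves \cite{IMN}
and Marques-Neves-Song \cite{MNS}.

The map $\Phi$ is constructed in Section \ref{collapse_sect}. Section
\ref{variation_sect} contains the comparison of widths and the proof of Theorem
\ref{main}. In Appendix \ref{bumpy_sect} we prove the version of White's bumpy
metrics theorem \cite{W} that we need.

\section{Collapsing an open set onto a minimal hypersurface}
\label{collapse_sect}

The next lemma is the main tool of the paper. Its estimate holds for all cycles
at once, however irregular they are and however far they lie from $\Si$. No
stability is assumed.

\begin{lemma}\label{collapse}
Let $F\in\cE$, let $\Si$ be a smooth closed embedded $F$-minimal hypersurface,
and let $z_1,\dots,z_k\in\Si$. Let $\phi\geq0$ be a smooth function on $M$ which
near $\Si$ is a positive multiple of $\dist(\cdot,\Si)^2$. Then there are a
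Lipschitz map $\Phi:M\to M$ and an open set $U\subset M$ containing
$z_1,\dots,z_k$ such that
\begin{enumerate}
\item[(i)] $\Phi$ is the identity on $\Si$, and $\Phi(U)\subset\Si$;
\item[(ii)] for every $T\in\cZ$ and every Borel set $Y\subset M$,
$$\mu_{\Phi_\#T}(Y)\leq\int_{\Phi^{-1}(Y)}(1+\phi)\,d\mu_T;$$
\item[(iii)] if $\Gamma\in\cP_p$, then $\Phi_\#\circ\Gamma\in\cP_p$.
\end{enumerate}
\end{lemma}

We need two preparations. The first is a choice of coordinates, based on the
classical calibration of a field of extremals. In coordinates
$z=(x,y)\in\R^n\times\R$ we write covectors as $\nu=(\xi,\eta)$. We absorb the
volume density into $F$, so that $\bF$ is computed with Euclidean measure and
Euclidean unit conormals.

\begin{lemma}\label{coords}
Around any point of an $F$-minimal hypersurface $\Si$ there are coordinates in
which $\Si=\{y=0\}$ and, for all $z$,
\begin{equation}\label{normalform}
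F(z;0,1)=1,\qquad D_\xi F(z;0,1)=0.
\end{equation}
\end{lemma}

\begin{proof}
Start with coordinates in which $\Si$ is a hyperplane. On a small enough ball
in $\Si$, the Dirichlet problem for the linearised Euler-Lagrange operator is
uniquely solvable, and the solution with boundary value $1$ is positive. By the
implicit function theorem, the $F$-minimal graphs with small constant boundary
values then foliate a neighbourhood of the centre. Let $y$ be a submersion
whose level sets are these graphs, with $y=0$ on $\Si$.

Put $V:=D_\nu F(z;dy)$. This vector field is transverse to the leaves, since
$dy(V)=F(z;dy)>0$. The Euler-Lagrange equation of the leaves is $\dv V=0$. Hence
the $n$-form $\iota_V\mathrm{vol}$ is closed, and it descends to a volume form
on the local space of flow lines of $V$. Choose coordinates $x$ on that space in
which this form is $dx^1\wedge\cdots\wedge dx^n$. In the coordinates $(x,y)$, if
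$\rho$ is the volume density, we then have $\rho V=\partial_y$. After absorbing
$\rho$ into $F$, this reads $D_\nu F(z;0,1)=(0,1)$, and \eqref{normalform}
follows by homogeneity.
\end{proof}

The second preparation is the point at which $n\geq2$ is essential.

\begin{lemma}\label{bump}
Let $B\subset\R^n$, $n\geq2$, be a ball centred at $0$. Let
$L=\dv(A\nabla\,\cdot\,)$, where $A$ is smooth, symmetric and positive definite
on $\overline B$. For every $\ep>0$ there is $\psi\in C_c^\infty(B,[0,2])$ with
$\psi(0)=2$ such that, for some $C<\infty$,
$$L\psi\leq\ep,\qquad|\nabla\psi|\leq C\psi^{3/4},\qquad
|\nabla^2\psi|\leq C\psi^{1/2}.$$
\end{lemma}

\begin{proof}
Let $G$ be the Green function of $-L$ on $B$ with pole $0$. It is smooth and
positive on $B\setminus\{0\}$, and it tends to infinity at $0$ because $n\geq2$
(see \cite{LSW}). Take $\zeta\in C_c^\infty(B,[0,1])$ equal to $1$ near $0$, and
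a smooth concave function $\beta$ with $\beta(s)=s$ for $s\leq1$ and $\beta(s)=2$
for $s\geq3$. For $t>0$ set $\psi:=\beta(t\zeta^4G)$, which equals $2$ near $0$.
Since $\beta''\leq0$ and $0\leq\beta'\leq1$,
$$L\psi\leq t\sup_{B\setminus\{0\}}|L(\zeta^4G)|,$$
and this is at most $\ep$ for small $t$. The derivative bounds are clear where
$\psi\geq1$. On the rest of the support of $\zeta$ we have $\psi=t\zeta^4G$, with
$G$ bounded below and bounded in $C^2$, so they hold there as well.
\end{proof}

\begin{rmk}
Lemma \ref{bump} is false for $n=1$. Correspondingly, higher multiplicities do
occur on open sets of metrics on the two-sphere \cite{CM2}.
\end{rmk}

\begin{proof}[Proof of Lemma \ref{collapse}]
Around each $z_i$ we construct a map which preserves an arbitrarily small
coordinate box and is the identity outside a compact subset of it. We can take
the boxes disjoint, so it is enough to describe one of them.

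Use the coordinates of Lemma \ref{coords}, centred at the given point, on a
neighbourhood of a closed box $\overline B\times[-y_0,y_0]$. The height
$y_0\leq1$ will be reduced later. Call $\nu=(\xi,\eta)$ \emph{normalised} if
$\eta\geq0$ and $\max(|\xi|,\eta)=1$. By \eqref{normalform} and ellipticity there
is $c>0$ such that
\begin{equation}\label{coercive}
F(z;\xi,\eta)\geq\eta+c|\xi|^2\qquad\text{for normalised }\nu.
\end{equation}
Fix $\ep>0$ such that $\ep y^2\leq\phi(z)F(z;\nu)$ on the box for all normalised
$\nu$. Let
$$A(x):=D_\xi^2F((x,0);0,1),$$
and take $\psi$ from Lemma \ref{bump}. The construction involves a further small
parameter $\delta>0$. Constants denoted by $C$, or implicit in $O(\cdot)$, may
depend on $F$ and $\psi$, but not on $\delta$ or on the reduced value of $y_0$.
The symbols $\nabla$ and $\dv$ refer to the $x$ variables.

\emph{Step 1: Definition of the map.}
For $y\geq0$ let $h(y):=2\delta\big(\sqrt{1+y/\delta}-1\big)$. Then
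\begin{equation}\label{hprops}
0<h'\leq1,\qquad yh'\leq h\leq\min(y,2yh').
\end{equation}
For $t\in[0,2]$ and $y>0$, the inequality $y>th(y)$ holds exactly when
$y>\ell(t):=4\delta t\max(t-1,0)$. For $y\geq\ell(t)$ put
$$H(t,y):=\int_{\ell(t)}^y(1-th'(s))\,h(s)\,ds.$$
By \eqref{hprops}, the factor $1-th'$ lies in $(0,1]$ for $s>\ell(t)$.
Differentiating $\ell=th(\ell)$ gives $(1-th'(\ell))\ell'=h(\ell)$ for $t>1$. It
follows that $H$ is $C^1$ on $\{y>\ell(t)\}$, with
\begin{equation}\label{Hprops}
0\leq H\leq\min\big(\tfrac12y^2,\,yh(y)\big),\qquad
\partial_tH=-\tfrac12h(y)^2-\tfrac12h(\ell(t))^2.
\end{equation}
The set to be collapsed is $K:=\{|y|\leq\ell(\psi(x))\}$. It contains
$\{y=0\}$ and the open neighbourhood $U:=\{|y|<\ell(\psi(x))\}$ of the origin.
On $K$ define $\Phi_0(x,y):=(x,0)$. Above $K$ define
$$\Phi_0(x,y):=(x+a,\,w),\qquad
w:=y-\psi(x)h(y),\qquad a:=H(\psi(x),y)\,A\nabla\psi.$$
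Below $K$ extend $w$ oddly and $a$ evenly in $y$. Since $w$ and $a$ vanish on
$\partial K$, the map $\Phi_0$ is Lipschitz. It is $C^1$ away from $K$, and it is
the identity where $\psi=0$.

A $C^1$ map takes a hypersurface element with conormal $\nu$ to one with conormal
$\nu'$, obtained by applying the cofactor matrix of the differential to $\nu$.
We claim that if $y_0$ is small, independently of $\delta$, then away from $K$
\begin{equation}\label{pointwise}
F(\Phi_0(z);\nu')\leq F(z;\nu)+\ep y^2\qquad\text{for normalised }\nu.
\end{equation}
Since $F$ is even, reflection in $y$ preserves both \eqref{normalform} and $A$.
We may therefore work above $K$.

\emph{Step 2: The cofactor matrix.}
Set
$$\tau:=\psi h'\in[0,1),\qquad\sigma:=w_y=1-\tau,\qquad
q:=\nabla w=-h\nabla\psi.$$
The horizontal displacement $a$ was chosen so that
\begin{equation}\label{aprops}
a_y=-\sigma Aq,\qquad
\dv a+\tfrac12Aq\cdot q\leq H\,L\psi\leq\tfrac12\ep y^2.
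\end{equation}
The inequalities follow from \eqref{Hprops} and the identity
$\dv a=H\,L\psi+\partial_tH\,A\nabla\psi\cdot\nabla\psi$. From \eqref{hprops},
\eqref{Hprops} and Lemma \ref{bump} we also obtain
\begin{equation}\label{sizes}
|w-y|\leq2y\tau,\qquad|q|\leq Cy\tau^{3/4},\qquad
|a|+|\nabla a|\leq Cyh\psi^{1/2}\leq Cy^2\tau^{1/2}.
\end{equation}
For small $y_0$ the matrix $P:=I+D_xa$ is thus close to the identity, and
$$D\Phi_0=\begin{pmatrix}P&-\sigma Aq\\ q^T&\sigma\end{pmatrix},\qquad
J:=\det D\Phi_0=\sigma\det P\,(1+q\cdot P^{-1}Aq)>0.$$
Solving $(D\Phi_0)^T\nu'=J\nu$ for $\nu'=(\xi',\eta')$ gives
$$\eta'=\det P\,(\eta+\sigma\,\xi\cdot P^{-1}Aq),\qquad
\xi'=P^{-T}(J\xi-\eta'q).$$
For normalised $\nu$, the bounds \eqref{sizes} now yield
\begin{equation}\label{cofactor}
\begin{aligned}
\eta'&=\eta+\eta\dv a+\sigma Aq\cdot\xi+O(y^3),\\
\xi'&=\sigma\xi-\eta q+O\big(y^2\tau^{1/2}|\xi|+y^3\big).
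\end{aligned}
\end{equation}

\emph{Step 3: Proof of \eqref{pointwise}.}
Write $E:=y\tau^{3/4}|\xi|^2+y^2\tau^{1/2}|\xi|+y^3$. We first show that
\begin{equation}\label{intermediate}
F(\Phi_0(z);\nu')\leq F(z;\sigma\xi,\eta)+\tfrac12\ep y^2+CE.
\end{equation}
If $|\xi|=1$, then $|\Phi_0(z)-z|+|\nu'-(\sigma\xi,\eta)|\leq CE$, and
\eqref{intermediate} holds because $F$ is locally Lipschitz.

Otherwise $\eta=1$, and $\eta'\geq\frac12$ for small $y_0$. Write
$F(z;\xi,\eta)=\eta+R(z;\xi,\eta)$ for $\eta>0$. By \eqref{normalform}, the
smooth function $R$ vanishes to second order along $\{\xi=0\}$, so its
derivatives in $z$ and $\eta$ are $O(|\xi|^2)$. We have
$$|\Phi_0(z)-z|+|\eta'-1|\leq C(y\tau^{3/4}+y^2\tau^{1/2}+y^3),\qquad
|\xi'|^2\leq C(|\xi|^2+y^2),$$
and $|\xi'-(\sigma\xi-q)|\leq CE$. Therefore
$$R(\Phi_0(z);\xi',\eta')=R(z;\sigma\xi-q,1)+O(E).$$
At the point $(z;\sigma\xi,1)$ we have $D_\xi R=\sigma A\xi+O(|\xi|^2+y|\xi|)$
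and $D^2_\xi R=A+O(|\xi|+y)$. Taylor's theorem and \eqref{sizes} give
$$R(z;\sigma\xi-q,1)=R(z;\sigma\xi,1)-\sigma Aq\cdot\xi+\tfrac12Aq\cdot q+O(E).$$
Now add the expression for $\eta'$ from \eqref{cofactor}. The terms
$\sigma Aq\cdot\xi$ cancel, leaving
$$F(\Phi_0(z);\nu')=F(z;\sigma\xi,1)+\dv a+\tfrac12Aq\cdot q+O(E).$$
By \eqref{aprops}, this proves \eqref{intermediate}.

Next, convexity of $F$ and \eqref{coercive} imply that
$$F(z;\sigma\xi,\eta)\leq\sigma F(z;\xi,\eta)+\tau\eta
\leq F(z;\nu)-c\tau|\xi|^2,$$
while Young's inequality bounds the error in \eqref{intermediate} by
$CE\leq c\tau|\xi|^2+C'y^3$. Here $C'$ is again independent of $\delta$ and
$y_0$. We now fix $y_0$ so small that in addition $C'y_0\leq\ep/2$, and
\eqref{pointwise} follows.

\emph{Step 4: Proof of (i) and (ii).}
Take $\vartheta\in C_c^\infty((-y_0,y_0),[0,1])$ equal to $1$ for
$|y|\leq y_0/2$. Define
$$\Phi(z):=z+\vartheta(y)(\Phi_0(z)-z),$$
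extended by the identity to the rest of $M$. As $\delta\to0$, the set $K$ shrinks
to $\{y=0\}$. Moreover $h,h'\to0$ uniformly on $[y_0/2,y_0]$, so $\Phi$ converges
to the identity in $C^1$ on $\{y_0/2\leq|y|\leq y_0\}$, where $\ep y^2$ is
bounded below. For small $\delta$, therefore, (i) holds, and $\Phi$ satisfies
\eqref{pointwise} away from $K$. By the choice of $\ep$ and by homogeneity,
$$F(\Phi(z);\nu')\leq(1+\phi(z))F(z;\nu)$$
there, for every $\nu$. The projection $(x,y)\mapsto(x,0)$ satisfies the same
inequality by \eqref{coercive}, since for it $\nu'=(0,\eta)$. On $K$ the map
$\Phi$ agrees with this projection, so their tangential differentials agree
almost everywhere on $T\cap K$. The mod two cycle $\Phi_\#T$ is carried by the
points with an odd number of preimages in $T$. Hence (ii) follows from the area
formula.

\emph{Step 5: Proof of (iii).}
Linear interpolation in the box gives a Lipschitz homotopy from the identity to
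$\Phi$. The masses of the cycles $\Gamma(s)$ are bounded, by \eqref{noconc}, so
this induces a homotopy from $\Gamma$ to $\Phi_\#\circ\Gamma$ in the flat
topology. It remains to check \eqref{noconc} for $\Phi_\#\circ\Gamma$.

Extend $a$ by zero on $K$. By \eqref{sizes}, the map
$\Psi(x,y):=(x+\vartheta a,y)$ is a homeomorphism of the box which fixes $K$
pointwise, and it is an orientation-preserving $C^1$ diffeomorphism of the
complement of $K$. Thus $\Phi\circ\Psi^{-1}(x,y)=(x,W(x,y))$, where $W=0$ on $K$
and $W_y>0$ away from $K$. It follows that $\Phi$ is at most two-to-one on the
closure $Q$ of $\Phi^{-1}(M\setminus\Si)$.

Given $\rho>0$, compactness of $Q$ then provides $r\in(0,\rho)$ such that every
set $Q\cap\Phi^{-1}(B_r(z))$ is covered by two balls of radius $\rho$. A mod two
cycle covers $\Si$ at most once, so by (ii)
$$\mu_{\Phi_\#T}(B_r(z))\leq\mu_\Si(B_\rho(z))
+2\max(1+\phi)\sup_{z'\in M}\mu_T(B_\rho(z')).$$
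For $T=\Gamma(s)$, the right-hand side tends to zero with $\rho$, uniformly in
$s$ and $z$.
\end{proof}

\section{Variation of the widths in the nondegenerate case}
\label{variation_sect}

A closed embedded $F$-minimal hypersurface is \emph{nondegenerate} if its
linearised Euler-Lagrange operator, acting on sections of the normal bundle, has
trivial kernel. Suppose that $\Si_0$ is nondegenerate for $F_0$, and fix
$\alpha\in(0,1)$. The implicit function theorem gives $r>0$ and an open
neighbourhood $\cU\subset\cE$ of $F_0$ with the following property. For each
$F\in\cU$ there is exactly one $F$-minimal normal graph $\Si(F)$ over $\Si_0$ with
$C^{2,\alpha}$ norm less than $r$. It is smooth and nondegenerate, it depends
continuously on $F$, and it is differentiable along smooth curves in $\cU$.

A multiplicity $m$ on $\Si_0$ induces one on each $\Si(F)$. We call
$(\cU,\Si(\cdot),m)$ a \emph{branch}. For each $p$, the set
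\begin{equation}\label{Zdef}
Z:=\{F\in\cU\ :\ (\Si(F),m)\text{ is a realisation of }\omega_p(F)\}
\end{equation}
is closed in $\cU$, by continuity of $\omega_p$.

\begin{prop}\label{persist}
Suppose that $Z\cap[F]$ is a neighbourhood of $F$ in $[F]$. Then $m\equiv1$, and
the class of $\Si(F)$ in $H_n(M;\Z_2)$ is zero.
\end{prop}

\begin{proof}
Write $\Si:=\Si(F)$. All measures $\mu_T$ below are taken with respect to $F$.
Choose $\phi$ as in Lemma \ref{collapse}, and scale it down until
$F_1:=(1+\phi)F$ is also an interior point of $Z\cap[F]$ in $[F]$. Both $\phi$ and
$d\phi$ vanish on $\Si$, so $\Si$ is $F_1$-minimal. By uniqueness $\Si(F_1)=\Si$,
and hence
\begin{equation}\label{samewidth}
\omega_p(F_1)=\omega_p(F).
\end{equation}
For $v\in C^\infty(M)$ and small $t$, the integrand $(1+tv)F_1$ lies in $Z$. Each
component of $\Si$ is critical for $F_1$, so the motion of the hypersurface does
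not contribute to first order, and
\begin{equation}\label{derivative}
\frac{d}{dt}\Big|_{t=0}\omega_p\big((1+tv)F_1\big)=\int_\Si mv\,d\mu_\Si.
\end{equation}

\noindent{\bf Claim:} Let $\Phi$ be a map given by Lemma \ref{collapse}. Suppose
that $v\in C^\infty(M)$ and $b\in\R$ satisfy
\begin{equation}\label{test}
\bF(\Phi_\#T)\leq\int(1+v)(1+\phi)\,d\mu_T+b\qquad\text{for all }T\in\cZ.
\end{equation}
Then $\int_\Si mv\,d\mu_\Si+b\geq0$.

\medskip
Indeed, by Lemma \ref{collapse}(ii), \eqref{test} also holds with $v=0$ and $b=0$.
Taking a convex combination of the two inequalities, we find for $t\in[0,1]$ that
$$\bF(\Phi_\#T)\leq\int(1+tv)(1+\phi)\,d\mu_T+tb.$$
Apply this to the cycles of an arbitrary $p$-sweepout. By Lemma
\ref{collapse}(iii), for small $t\geq0$ we obtain
$$\omega_p(F)\leq\omega_p\big((1+tv)F_1\big)+tb.$$
Equality holds at $t=0$ by \eqref{samewidth}, so the claim follows from
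\eqref{derivative}.

We first use the claim to determine the multiplicity. Given a point of $\Si$,
take $\Phi$ and $U$ from Lemma \ref{collapse} for that point. Let
$D\subset U\cap\Si$ be an open disc in $\Si$ around it. The set
$U_D:=U\cap\Phi^{-1}(D)$ is open in $M$ and meets $\Si$ exactly in $D$. Let
$\chi\in C_c^\infty(U_D,[0,1])$. By Lemma \ref{collapse}(ii),
\begin{equation}\label{outside}
\mu_{\Phi_\#T}(M\setminus D)\leq\int(1-\chi)(1+\phi)\,d\mu_T.
\end{equation}
Since we work modulo two, we also have $\mu_{\Phi_\#T}(D)\leq\mu_\Si(D)$. Thus
\eqref{test} holds with $v=-\chi$ and $b=\mu_\Si(D)$, and the claim gives
$$\int_Dm\chi\,d\mu_\Si\leq\mu_\Si(D).$$
Letting $\chi$ increase to $1$ on $U_D$, we conclude that $m=1$ on $D$. Hence
$m\equiv1$.

Now suppose that $\Si$ is nonzero in $H_n(M;\Z_2)$. By Poincar\'e duality, some
embedded closed curve meets $\Si$ transversally in an odd number of points
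$z_1,\dots,z_k$. Take $\Phi$ and $U$ from Lemma \ref{collapse} for these points.
Let $N$ be an open tubular neighbourhood of the curve, so thin that
$\overline N\cap\Si\subset U$, and this time set $D:=N\cap\Si$.

Cut two copies of $M$ along $\Si$ and glue them crosswise. This gives a double
cover $\pi:\tilde M\to M$ in which $\pi^{-1}(\Si)$ is the boundary of the first
copy $\Omega_0$. Since $k$ is odd, $\pi^{-1}(N)$ is connected. For any
$S=\partial\Omega\in\cZ$, the symmetric difference
$\Omega_0\triangle\pi^{-1}(\Omega)$ has boundary $\pi^{-1}(\Si+S)$. The deck
transformation exchanges this set with its complement, so it fills exactly half
of $\pi^{-1}(N)$. The relative isoperimetric inequality in $\pi^{-1}(N)$ therefore
gives $\kappa>0$, independent of $S$, such that
\begin{equation}\label{parity}
\kappa\leq\mu_{\Si+S}(N)=\mu_\Si(D)-\mu_S(D)+\mu_S(N\setminus\Si).
\end{equation}

The closure of $\Phi^{-1}(N\setminus\Si)$ is disjoint from $\Si$. Indeed, a common
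point would be fixed by $\Phi$, and so would lie in
$\overline N\cap\Si\subset U$, whereas $\Phi$ maps the open set $U$ into $\Si$.
We can thus choose a smooth function $\zeta\geq0$ which equals $1$ on
$\Phi^{-1}(N\setminus\Si)$ and vanishes on $\Si$. Take $U_D$ and $\chi$ as before,
so that \eqref{outside} still holds. Applying \eqref{parity} to $S=\Phi_\#T$, and
using Lemma \ref{collapse}(ii), we get
$$\mu_{\Phi_\#T}(D)\leq\int\zeta(1+\phi)\,d\mu_T+\mu_\Si(D)-\kappa.$$
Adding \eqref{outside} gives \eqref{test} with $v=\zeta-\chi$ and
$b=\mu_\Si(D)-\kappa$. The claim now states that
$$\int_D\chi\,d\mu_\Si\leq\mu_\Si(D)-\kappa,$$
which is a contradiction as $\chi$ increases to $1$ on $U_D$.
\end{proof}

\subsection{A proof of Theorem \ref{main}}

Consider the space of pairs $(F,\Si)$, where $F\in\cE$ and $\Si$ is a closed
embedded nondegenerate $F$-minimal hypersurface, with the smooth topology. This
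space is second countable, and each branch traces out an open subset of it. Each
$\Si$ carries only countably many multiplicities. Hence there is a countable
family of branches such that every triple $(F,\Si,m)$ with $\Si$ nondegenerate
lies on one of them.

Call a branch \emph{bad} if $m\not\equiv1$, or if its hypersurfaces are nonzero in
$H_n(M;\Z_2)$. For a bad branch and any $p$, Proposition \ref{persist} shows that
the set $Z$ of \eqref{Zdef} has empty interior in every conformal class. Since $Z$
is closed in an open subset of the metrisable space $\cE$, it is a countable union
of closed subsets of $\cE$. Each of these also has empty interior in every
conformal class.

Take the complements of all these closed sets, as $p$ ranges over $\N$ and the
branch ranges over the bad members of our countable family. Let $\cG$ be the
intersection of these complements with the open sets of Lemma \ref{bumpy}. Every
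conformal class is homeomorphic to $C^\infty(M)$, so $\cG$ is dense in it by the
Baire category theorem.

If $F\in\cG$ and $(\Si,m)$ realises $\omega_p(F)$, then $\Si$ is nondegenerate. So
$(F,\Si,m)$ lies on a branch of our family, and this branch cannot be bad. Thus
$m\equiv1$ and $\Si$ is zero in $H_n(M;\Z_2)$. A closed embedded hypersurface which
is null-homologous modulo two bounds a smooth region. \qed

\appendix

\section{Nondegeneracy within a conformal class}
\label{bumpy_sect}

The following is the analogue for integrands of White's theorem \cite{W}, and it
is proved by the same transversality method.

\begin{lemma}\label{bumpy}
There are countably many open subsets of $\cE$, each meeting every conformal class
in a dense subset, such that for $F$ in their intersection every smooth closed
embedded $F$-minimal hypersurface is nondegenerate.
\end{lemma}

\begin{proof}
Choose countably many closed embedded hypersurfaces $S$, each with a tubular
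neighbourhood identified with its normal bundle, such that every smooth closed
embedded hypersurface is the graph of a section of $C^3$ norm at most one over some
$S$. Fix $S$, and let $\mathcal K$ be the closure of the set of these sections in
$C^{2,\alpha}$, which is compact.

Let $\mathcal M(F,s)\in C^{0,\alpha}$ be the Euler-Lagrange operator of $\bF$ at
the graph of $s$. It is elliptic, so its zeros are smooth and $D_s\mathcal M$ is
Fredholm of index zero. Let $\mathcal B_S$ be the set of $F$ for which
$D_s\mathcal M(F,s)$ is invertible at every zero $s\in\mathcal K$. This set is open
because $\mathcal K$ is compact. We must show that it is dense in each class
$[F]$.

Let $s$ be a zero of $\mathcal M(F,\cdot)$, and let $v\in C^\infty(M)$ vanish on its
graph. Up to a nowhere vanishing factor, the derivative of $\mathcal M(e^{tv}F,s)$
at $t=0$ is $dv(D_\nu F)$, evaluated at the conormal of the graph. The vector
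$D_\nu F$ is transverse to the graph, so every smooth section arises in this way.

By compactness there is therefore a finite-dimensional space
$\mathcal V\subset C^\infty(M)$ such that the map
$(v,s)\mapsto\mathcal M(e^vF,s)$ is a submersion at $(0,s)$ for every zero
$s\in\mathcal K$. Near these points its zero set is covered by finitely many smooth
manifolds of dimension $\dim\mathcal V$. For small $v$, these manifolds contain all
zeros $(v,s)$ with $s\in\mathcal K$. The regular points of their projections to
$\mathcal V$ are exactly the points at which $D_s\mathcal M$ is invertible. By
Sard's theorem, $e^vF\in\mathcal B_S$ for almost every small $v\in\mathcal V$.
\end{proof}

\end{document}
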